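\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\tr}{{\rm t}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\one}{{\bf 1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Lower bounds for bi-Lipschitz quotient embeddings\\ of unlabeled point clouds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The symmetric group $S_\ell$ acts on $\ell$-tuples of vectors in $\R^n$, and the metric on the orbit space is the quadratic Wasserstein distance between point clouds. We show that every embedding of this orbit space into a Hilbert space or into $L^1$ has distortion at least $2^{c\sqrt{\log \ell}}$, already for $n=2$. So, unlike for the earth mover distance, there is no embedding with polylogarithmic distortion. The best previous lower bound that we know of has order $\sqrt{\log\ell}$. The square root of a Gram matrix is a Lipschitz invariant, and Derksen used this to construct embeddings. Our obstruction involves a similar square root, formed from an arbitrary embedding.
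\end{abstract}
\maketitle

\section{Introduction}

\subsection{The orbit problem for unlabeled points}
A cloud of $\ell$ points in $\R^n$ can be stored as a matrix $A=[a_1\ a_2\ \cdots\ a_\ell]\in\R^{n\times\ell}$. If the points carry no labels, then the cloud is the orbit of $A$ under the group $S_\ell$ that permutes the columns. The distance between two orbits is
$$
d_{S_\ell}(A,B)=\min_{\pi\in S_\ell}\Big(\sum_{i=1}^\ell\|a_i-b_{\pi(i)}\|^2\Big)^{1/2}.
$$
Up to a factor $\sqrt\ell$, this is the Wasserstein distance $W_2$ between the two empirical measures.

\begin{definition}
A map $\phi$ from $\R^{n\times \ell}$, or from a subset of it, to a normed space has {\em distortion at most $D$} if there is a constant $s>0$ with
$$
s\,d_{S_\ell}(A,B)\leq\|\phi(A)-\phi(B)\|\leq Ds\,d_{S_\ell}(A,B)
$$
for all $A,B$. If such a $D$ exists, we call $\phi$ {\em $S_\ell$-bi-Lipschitz}.
\end{definition}

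\subsection{Bi-Lipschitz feature maps}
For the orthogonal group acting on labeled points, the distortion does not grow with $\ell$. Derksen \cite{Derksen} showed that
\begin{equation}\label{eq:derksen}
d_{\OO(n)}(A,B)\leq\big\|\sqrt{A^\tr A}-\sqrt{B^\tr B}\big\|\leq\sqrt2\,d_{\OO(n)}(A,B)
\end{equation}
(see also \cite{AY,BD}). For $S_\ell$ and $n=1$, sorting gives distortion $1$. For $n\geq 2$, Almgren \cite{Almgren} constructed $S_\ell$-bi-Lipschitz maps by sorting projections. Maps of this kind can achieve distortion $O(\ell^2)$, and they cannot do better than order $\sqrt\ell$ (see \cite{DWTFB}).

Much less is known about arbitrary maps into Hilbert space. Andoni, Naor and Neiman \cite{ANN} embedded the square root of every finite metric into the quadratic Wasserstein space over $\R^3$. Applied to expanders, their construction gives a lower bound of order $\sqrt{\log\ell}$ for $n\geq3$. We know of no larger lower bound in any dimension. Cahill, Iverson and Mixon \cite{CIM} deduced that the square-summable sequences in $\R^n$ modulo permutations have no bi-Lipschitz embedding into Hilbert space when $n\geq3$. The case $n=2$ is listed as open in \cite{BDMQV}.

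These results leave open whether polylogarithmic distortion is possible. It is possible for the earth mover distance, where one minimizes $\sum_i\|a_i-b_{\pi(i)}\|$. For clouds in the grid $\{0,1,\dots,\ell\}^2$, that distance embeds into $L^1$ with distortion $O(\log\ell)$ (see \cite{Charikar,IT}, and \cite{KN,NS,GORY} for lower bounds).

\subsection{Permutation actions on tuples of vectors}
Our main result shows that the quadratic distance behaves differently. Throughout, $c$ and $C$ denote positive absolute constants that may change from one occurrence to the next.

\begin{theorem}\label{theo:main}
Suppose that $n\geq2$ and that $\ell$ is sufficiently large. Every $S_\ell$-bi-Lipschitz map from $\R^{n\times\ell}$ to a Hilbert space has distortion at least $2^{c\sqrt{\log\ell}}$.
\end{theorem}

The obstruction is a finite set, and it uses the lower Lipschitz bound at only one scale.

\begin{theorem}\label{theo:finite}
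Let $J\geq2$ be even and let $\ell\geq2^{CJ^2}$. There exist $r>0$ and a set $\mathcal X\subseteq\{0,1,\dots,\ell\}^{2\times\ell}$ with the following property. If $\phi$ maps $\mathcal X$ to a Hilbert space and $\|\phi(A)-\phi(B)\|\leq d_{S_\ell}(A,B)$ for all $A,B\in\mathcal X$, then there are $A,B\in\mathcal X$ with
$$
d_{S_\ell}(A,B)\geq r\qquad\mbox{and}\qquad\|\phi(A)-\phi(B)\|\leq C\sqrt J\,2^{-J/4}\,r.
$$
\end{theorem}

This allows us to replace the Hilbert space by $L^1$.

\begin{theorem}\label{theo:L1}
For sufficiently large $\ell$, every $S_\ell$-bi-Lipschitz map $\{0,1,\dots,\ell\}^{2\times\ell}\to L^1$ has distortion at least $2^{c\sqrt{\log\ell}}$.
\end{theorem}

It also answers the question about the plane.

\begin{corollary}\label{cor:infinite}
The space of square-summable sequences in $\R^2$ modulo permutations has no bi-Lipschitz embedding into a Hilbert space or into $L^1$.
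\end{corollary}

A qualitative statement of this kind for the quadratic Wasserstein space over $\R^2$ is attributed in \cite{ANN} to unpublished work of Austin and Naor. Our contribution is the rate. We do not prove a matching upper bound.

\subsection{An approach using square roots}
Our clouds are drawn on a series-parallel graph. Each vertex holds a pile of points, and each edge has a gap that may or may not be bridged by a chain of points. Changing the sizes of the piles is, up to boundary effects, an action of a lattice. Given a feature map $\phi$, we form the Gram matrix of its translates under this lattice. That matrix is diagonalized by the Fourier transform, and its eigenvalues form a density $\rho$ on a torus.

The triangle inequality and Plancherel's theorem show that $\sqrt\rho$ changes little when a few bridges are moved, an estimate that resembles the upper bound in (\ref{eq:derksen}) in the elementary case of commuting Gram matrices. It follows that a typical frequency cannot tell where the bridges are. On the other hand, transport across bridges is cheap, which forces the phase differences across them to cancel on average. The cancellation must come from rare frequencies with large phase differences, and this doubles the mean absolute phase difference. Iterating through $J$ levels gives a factor $2^{J/2}$ with $2^{O(J^2)}$ points.

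Several ingredients come from earlier work. Chains of points are used to lower transport costs in \cite{ANN}. Our graph is a variant of the diamond graphs in \cite{NR}. Averaging an embedding over translations goes back to \cite{AMM}, and Fourier analysis is applied to transport metrics in \cite{KN,NS}. A lower bound of a similar shape was recently obtained for edit distance \cite{Edit}; we do not use it.

\subsection{Applications}
A standard way to find the nearest orbit in a database is to apply a feature map and then search for the nearest neighbor in euclidean space (see \cite{Derksen,CIM}). The guaranteed approximation factor is the distortion. By Theorem~\ref{theo:main}, no fixed feature map gives a polylogarithmic guarantee for unlabeled clouds, whatever its target dimension or computational cost. The same bound applies to any replacement for Almgren's embedding, and to any linearization of the distance $W_2$ between uniform measures on $\ell$ points. It says nothing about methods that adapt to the database.

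\section{Orbit metrics}

Fix an even integer $J\geq2$, and set
\begin{gather*}
k=2J,\qquad R=2^J,\qquad K=R^{14},\qquad Q=K^J,\qquad L_j=k^{J-j},\\
b_j=R^{4(j-J)-14},\qquad W_j=R/b_j,\qquad T=8/b_{-2},\qquad \eta=1/T.
\end{gather*}
We use $W_j$ only for $1\leq j\leq J$. In this range it is an integer with $RK\leq W_j\leq T$. From now on we write $d$ for $d_{S_\ell}$.

\subsection{A graph in the plane}
\begin{definition}
A {\em cell} of level $J$ is an edge, directed upward. A cell of level $j<J$ consists of $K$ {\em branches} that share their bottom and top vertices and are otherwise disjoint. Each branch consists of $k$ cells of level $j+1$ joined in series. The bottom and top vertices of a cell $g$ are $g^-$ and $g^+$.
\end{definition}

Let $\Gamma$ be a cell of level $0$, with vertex set $V$, and put $o=\Gamma^-$. A cell of level $j$ has $(kK)^{J-j}$ edges, and its upward paths from bottom to top have length $L_j$.

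A {\em state} $\sigma$ is a choice of one {\em marked} cell in every branch, at every level. An edge is {\em free} if it lies in no marked cell. By induction, every upward path from $o$ to $\Gamma^+$ contains exactly $(k-1)^J\geq L_0/2$ free edges.

To draw $\Gamma$, take a rectangle made of $K^J$ columns and $k^J$ rows of squares with side $4k^J$. Cut the rectangle of a cell into $K$ equal vertical strips, one for each branch. Cut each strip into $k$ equal rectangles, one for each cell of the branch. In the end every edge receives one square, and we draw the edge as the vertical segment that bisects this square. We draw a vertex as the shortest horizontal segment containing the ends of its edges. These ends lie in consecutive columns, so different vertices are drawn disjointly. We place the drawing in the positive quadrant with the corners of the squares at integer points.

The {\em gap} of an edge is the open segment of length $1$ directly above its midpoint. Removing all gaps leaves one connected component for each vertex, which we call its {\em hub}.

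\begin{lemma}\label{lem:drawing}
Two points of the drawing at distance less than $k^J$ lie in the same hub or on the same edge.
\end{lemma}
\begin{proof}
The drawing is a union of nodes and sides of a square grid of mesh $4k^J$. The two points lie on a common side, or they are both within distance $k^J$ of the same node. A side is an edge or part of a hub. Every point of the drawing within distance $k^J$ of a node belongs to the hub of that node.
\end{proof}

\subsection{The point clouds}
Let $V'=V\setminus\{o\}$, and let $N$ and $\nu$ be integers to be chosen below. Take a state $\sigma$ and a vector $M\in\{-2N,\dots,2N\}^{V'}$, and put $M_o=-\sum_{v\in V'}M_v$. The cloud $A(\sigma,M)$ has three kinds of points.
\begin{enumerate}
\item There is one {\em track point} at every point of $\nu^{-1}\Z^2$ that lies in a hub.
\item There are $Q(3|V|N+M_v)$ {\em loose points} at a fixed integer point of the hub of $v$, for every $v\in V$. This number is at least $QN$.
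\item For every edge and every $1\leq j\leq J$ there are $m_j=W_jK^j$ {\em bridge points} of level $j$. If the cell of level $j$ containing the edge is marked, then they lie at heights $1/m_j,2/m_j,\dots,1$ above the lower end of the gap. Otherwise they all lie at the lower end of the gap.
\end{enumerate}
The number $P$ of loose points and bridge points does not depend on $(\sigma,M)$, and $P\leq2^{CJ^2}N$. The drawing has total length $Y\leq 2^{CJ^2}$. By leaving the track points in place, we see that any two of our clouds have distance at most $Y\sqrt P$. Choose first an integer $N\geq T$ and then a power of two $\nu$, both at most $2^{CJ^2}$, such that
\begin{equation}\label{eq:choices}
\frac{4T}{N}\,Y\sqrt P\leq\eta\qquad\mbox{and}\qquad P\sqrt{Y/\nu}\leq\eta.
\end{equation}
The clouds then have at most $2^{CJ^2}$ points. To reach any larger number $\ell$, we add points at a fixed integer point of the hub of $o$. These points never have to be moved. Let $\mathcal X$ be the set of all $A(\sigma,M)$, with the columns in any order that we fix.

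All denominators of coordinates are powers of two of size at most $2^{CJ^2}$. So a multiple of $\mathcal X$ lies in $\{0,1,\dots,\ell\}^{2\times \ell}$ when $\ell\geq 2^{CJ^2}$. The property in Theorem~\ref{theo:finite} is invariant under scaling, so we can work with $\mathcal X$ itself.

\subsection{The distances}
Let $e_v$ for $v\in V'$ be the standard basis of $\Z^{V'}$, and put $e_o=0$. For a cell $g$ we define $h_g=e_{g^+}-e_{g^-}$.

\begin{lemma}\label{lem:distances}
The following estimates hold whenever both clouds are defined.
\begin{enumerate}
\item If $g$ is a cell of level $j$ and $1\leq f\leq T$ is an integer, then
$$
d\big(A(\sigma,M),A(\sigma,M+fh_g)\big)\leq\sqrt{QfL_j}+2\eta.
$$
\item If $h$ is the sum of $h_g$ over $p\leq K$ distinct marked cells of level $j$, then
$$
d\big(A(\sigma,M),A(\sigma,M+h)\big)\leq\sqrt{2QpL_j/W_j}+2\eta.
$$
\item If $\sigma$ and $\sigma'$ differ only in one branch, whose cells have level $j$, then
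$$
d\big(A(\sigma,M),A(\sigma',M)\big)\leq\sqrt{2QW_jL_j}.
$$
\item If $f$ is a positive integer, then
$$
d\big(A(\sigma,M),A(\sigma,M+fh_\Gamma)\big)\geq\sqrt{QfL_0/2}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that moving loose points inside hubs is almost free. To move a loose point between two track positions in one hub, join them by a simple path of at most $Y\nu$ steps of length $1/\nu$. Advance the loose point and the track points in the interior of the path by one step each. The resulting cloud has all its track positions filled and an extra point at the destination. The squared cost is at most $Y/\nu$. By the triangle inequality and (\ref{eq:choices}), any such rearrangement of all the loose points changes the orbit by at most $\eta$.

(1) Send $Qf$ points from $g^-$ to $g^+$, splitting them equally at every branching. Each edge of $g$ carries $fK^j$ points, and at every inner vertex the inflow equals the outflow. No vertex sends out more than $QT\leq QN$ points. So we can bring the required loose points to the lower ends of the gaps, let them all jump across at once, and then collect them inside the hubs. The jumps have squared cost $fK^j(kK)^{J-j}=QfL_j$. The other two steps cost at most $\eta$ each.

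(2) We proceed as in (1), with $f=1$ in each of the $p$ cells. These cells have no edges in common, and no vertex sends out more than $QK\leq QN$ points. Each edge has to carry $q=K^j$ points, and we now use its $m=m_j$ bridge points of level $j$. Move the $q$ loose points from height $0$ to the heights $1/m,\dots,q/m$. Move the bridge point at height $i/m$ to height $\min\{(i+q)/m,1\}$. This restores the bridge and leaves $q$ extra points at its upper end. At most $2m$ points move, each by at most $q/m$, so the squared cost is at most $2q^2/m=2K^j/W_j$. Now multiply by the number $p(kK)^{J-j}$ of edges.

(3) Only the bridge points of level $j$ in two cells move. There are $2(kK)^{J-j}m_j=2QW_jL_j$ of them, and each moves by at most $1$.

(4) Let $u(v)$ be the number of free edges on an upward path from $o$ to $v$. This does not depend on the path, because all upward paths from $o$ to $\Gamma^+$ have the same number of free edges. Extend $u$ to be constant on each hub and on each edge that is not free. It is then defined at all points of both clouds, and $0\leq u\leq k^J$.

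We claim that $|u(x)-u(y)|\leq\|x-y\|^2$. This is clear if $\|x-y\|\geq k^J$. Otherwise Lemma~\ref{lem:drawing} shows that $u(x)=u(y)$, unless $x$ and $y$ lie on opposite sides of the gap of a free edge. In that case $|u(x)-u(y)|=1\leq\|x-y\|^2$.

So the squared cost of every matching is at least the difference between the sums of $u$ over the two clouds. This difference is $Qf(k-1)^J\geq QfL_0/2$.
\end{proof}

\section{Square roots of Gram matrices}

In this section, $\phi$ is a map from $\mathcal X$ to a Hilbert space with $\|\phi(A)-\phi(B)\|\leq d(A,B)$. We may assume that the Hilbert space is complex and that $\phi$ vanishes at some point of $\mathcal X$. Put
$$
f_0=R^2/b_0,\qquad r=\sqrt{Qf_0L_0/2},
$$
and let $\varepsilon$ be the minimum of $\|\phi(A)-\phi(B)\|/r$ over all $A,B\in\mathcal X$ with $d(A,B)\geq r$. Such pairs exist by Lemma~\ref{lem:distances}(4). Our goal is an upper bound for $\varepsilon$.

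\subsection{The spectral density}
Define $F_\sigma(M)=\phi(A(\sigma,M))/\sqrt Q$, and set $F_\sigma(M)=0$ when the cloud is not defined. Let
$$
\chi(M)=\gamma\prod_{v\in V'}\max\{N-|M_v|,0\},
$$
where $\gamma>0$ is chosen so that $\sum_M\chi(M)^2=1$. For $\xi\in(\R/2\pi\Z)^{V'}$ we define
$$
G_\sigma=\chi F_\sigma,\qquad\widehat G_\sigma(\xi)=\sum_MG_\sigma(M)e^{-i\langle\xi,M\rangle},\qquad\rho_\sigma(\xi)=\|\widehat G_\sigma(\xi)\|^2.
$$
Integrals are taken with respect to the Haar probability measure on the torus. If we view the translates of $G_\sigma$ as the columns of a matrix, then its Gram matrix is the Fourier multiplier $\rho_\sigma$. So the feature map of (\ref{eq:derksen}) sends this matrix to $\sqrt{\rho_\sigma}$.

Put $\xi_o=0$. For a cell $g$, let $\delta_g(\xi)\in(-\pi,\pi]$ be the representative of $\langle\xi,h_g\rangle=\xi_{g^+}-\xi_{g^-}$.

\begin{proposition}\label{prop:density}
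The following estimates hold for every state $\sigma$.
\begin{enumerate}
\item If $g$ is a cell of level $j$ and $b_{-2}\leq t\leq1$, then
$$
\int\min\{\delta_g^2,t^2\}\,\rho_\sigma\leq CtL_j,\qquad\mbox{and hence}\qquad\int\one_{|\delta_g|\geq t}\,\rho_\sigma\leq CL_j/t.
$$
\item If $Z$ is the sum of $\delta_g$ over $p\leq K$ distinct marked cells of level $j$, then
$$
\int|e^{iZ}-1|^2\rho_\sigma\leq CpL_j/W_j.
$$
In particular, $\int\delta_g^2\,\rho_\sigma\leq CL_j/W_j$ for every marked cell $g$ of level $j$.
\item If $\sigma$ and $\sigma'$ differ only in one branch, whose cells have level $j$, then
$$
\int\big(\sqrt{\rho_\sigma}-\sqrt{\rho_{\sigma'}}\big)^2\leq2W_jL_j.
$$
\item We have
$$
\varepsilon^2f_0L_0\leq4\int|e^{if_0\delta_\Gamma}-1|^2\rho_\sigma+4\eta^2.
$$
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $h\in\Z^{V'}$ satisfies $\|h\|_\infty\leq T$ and $\|h\|_1\leq2T$. If $\chi(M)\neq0$, then $A(\sigma,M)$ and $A(\sigma,M+h)$ are both defined. We have
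$$
G_\sigma(M+h)-G_\sigma(M)=\chi(M)\big(F_\sigma(M+h)-F_\sigma(M)\big)+\big(\chi(M+h)-\chi(M)\big)F_\sigma(M+h).
$$
Since $\sum_{|m|\leq N}(N-|m|)^2\geq2N^3/3$, a unit translation changes $\chi$ by at most $2/N$ in the euclidean norm. Also $\|F_\sigma(M)\|\leq Y\sqrt P$ for all $M$. By (\ref{eq:choices}), the last term in the display has euclidean norm at most $\eta$ as a function of $M$. Plancherel's theorem gives
\begin{equation}\label{eq:plancherel}
\bigg|\Big(\int|e^{i\langle\xi,h\rangle}-1|^2\rho_\sigma\Big)^{1/2}-\Big(\sum_M\chi(M)^2\,\|F_\sigma(M+h)-F_\sigma(M)\|^2\Big)^{1/2}\bigg|\leq\eta.
\end{equation}

(1) By (\ref{eq:plancherel}) and Lemma~\ref{lem:distances}(1), we have $\int|e^{if\delta_g}-1|^2\rho_\sigma\leq CfL_j$ for $1\leq f\leq T$. Let $m=\lceil2\pi/t\rceil$, so that $7\leq m\leq8/t\leq T$. For $|x|\leq\pi$ we have
$$
\frac1m\sum_{f=1}^m|e^{ifx}-1|^2\geq c\min\{x^2/t^2,1\}.
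$$
Indeed, if $m|x|\geq2\pi$, then $|\sum_{f=1}^m\cos fx|\leq\pi/|x|\leq m/2$, and the left side is at least $1$. If $m|x|<2\pi$, we use $|e^{ifx}-1|\geq2f|x|/\pi$ for $f\leq m/2$. Now take $x=\delta_g$ and integrate.

(2) This follows from (\ref{eq:plancherel}) and Lemma~\ref{lem:distances}(2), because $\eta^2\leq1/W_j$. For the last statement, take $p=1$ and use $|x|\leq\frac\pi2|e^{ix}-1|$ for $|x|\leq\pi$.

(3) This resembles the commuting case of the upper bound in (\ref{eq:derksen}). By the triangle inequality, Plancherel's theorem and Lemma~\ref{lem:distances}(3),
$$
\int\big(\sqrt{\rho_\sigma}-\sqrt{\rho_{\sigma'}}\big)^2\leq\int\|\widehat G_\sigma-\widehat G_{\sigma'}\|^2=\sum_M\chi(M)^2\,\|F_\sigma(M)-F_{\sigma'}(M)\|^2\leq2W_jL_j.
$$

(4) Take $h=f_0h_\Gamma$, and note that $f_0\leq T$. By Lemma~\ref{lem:distances}(4) and the definition of $\varepsilon$, the sum over $M$ in (\ref{eq:plancherel}) is at least $\varepsilon^2f_0L_0/2$.
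\end{proof}

\subsection{Passing to a marked cell}
Choose the state $\sigma$ uniformly at random, so that the marks in different branches are independent. Define a random chain of cells $g_0,g_1,\dots,g_J$ as follows. We start with $g_0=\Gamma$. Given $g_j$, we pick one of its $K$ branches uniformly and independently, and let $g_{j+1}$ be the marked cell of that branch.

If $\Theta$ is a function on the torus that may depend on these random choices, we write $\langle\Theta\rangle={\mathbb E}\int\Theta\rho_\sigma$. For $0<a\leq b_j$ we define
$$
\Lambda_j(a)=\frac1{L_j}\Big\langle|\delta_{g_j}|\,\one_{a\leq|\delta_{g_j}|\leq b_j}\Big\rangle.
$$

\begin{proposition}\label{prop:doubling}
Suppose that $0\leq j<J$ and $\max\{b_{-2},R^{-9}b_j\}\leq a\leq b_j$. Then we have
$$
\Lambda_{j+1}(a/R)\geq2\Lambda_j(a)-Ck/R\qquad\mbox{and}\qquad\Lambda_{j+1}(b_j)\geq\Lambda_j(a)-Ck/R.
$$
\end{proposition}
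\begin{proof}
Write $g=g_j$, $g'=g_{j+1}$, $L=L_{j+1}$, $W=W_{j+1}$, $\Lambda=\Lambda_j(a)$ and $\tau=Rb_j$. Our parameters satisfy
$$
L_j=kL,\qquad k\tau<\pi,\qquad\tau W=R^{-2},\qquad KaW\geq R^2,\qquad W\geq RK,\qquad Wb_{j+1}=R.
$$
Let $g^1,\dots,g^k$ be the cells of the chosen branch of $g$, in order. Define
$$
\theta=\operatorname{sign}(\delta_g)\,\one_{a\leq|\delta_g|\leq b_j},\qquad\Omega=\big\{\xi\ :\ |\delta_{g^i}(\xi)|\leq\tau\mbox{ for all }i\big\}.
$$
Then $\langle\theta\delta_g\rangle=kL\Lambda$. By Proposition~\ref{prop:density}(1), we have in every state
\begin{equation}\label{eq:masses}
\int|\theta|\,\rho_\sigma\leq CkL/a\qquad\mbox{and}\qquad\int\one_{\Omega^c}\,\rho_\sigma\leq CkL/\tau.
\end{equation}

We first estimate the contribution of $\Omega$. Put $\Theta_i=\theta\one_\Omega\delta_{g^i}$. The sum $\sum_i\delta_{g^i}$ is congruent to $\delta_g$ modulo $2\pi$. On $\Omega$ they are equal, because $k\tau<\pi$. Since $|\theta\delta_g|\leq b_j=\tau/R$, it follows from (\ref{eq:masses}) that
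\begin{equation}\label{eq:average}
\frac1k\sum_{i=1}^k\langle\Theta_i\rangle=\frac1k\langle\theta\one_\Omega\delta_g\rangle\geq L\Lambda-CL/R.
\end{equation}
Condition on $g$, on the chosen branch, and on the marks in all other branches of $\Gamma$. This fixes the functions $\Theta_i$, and the mark in the chosen branch is still uniform. Let $\sigma_i$ be the state in which $g^i$ is marked. By Proposition~\ref{prop:density}(1), we have $\int\Theta_i^2\rho_\sigma\leq C\tau L$ in every state. Write $\rho-\rho'=(\sqrt\rho+\sqrt{\rho'})(\sqrt\rho-\sqrt{\rho'})$. The Cauchy--Schwarz inequality and Proposition~\ref{prop:density}(3) give, for all $i$ and $i'$,
$$
\Big|\int\Theta_i\rho_{\sigma_i}-\int\Theta_i\rho_{\sigma_{i'}}\Big|\leq C\sqrt{\tau L}\,\sqrt{WL}=CL/R.
$$
Average over $i$ and $i'$ and remove the conditioning. The first integral becomes $\langle\theta\one_\Omega\delta_{g'}\rangle$, and the second becomes the left side of (\ref{eq:average}). So
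\begin{equation}\label{eq:low}
\langle\theta\one_\Omega\delta_{g'}\rangle\geq L\Lambda-CL/R.
\end{equation}

Next we show that the contribution of $\Omega^c$ nearly cancels this. Condition on $\sigma$ and $g$. This fixes $\theta$, and $g'$ is uniform among the $K$ marked cells in the branches of $g$. Let $Z$ be the sum of the $K$ corresponding functions $\delta_{g'}$. For every real number $Z$ we have $|Z|\leq\frac\pi2|e^{iZ}-1|+Z^2$. Proposition~\ref{prop:density}(2) gives
$$
\int|e^{iZ}-1|^2\rho_\sigma\leq CKL/W\qquad\mbox{and}\qquad\int Z^2\rho_\sigma\leq CK^2L/W.
$$
Together with (\ref{eq:masses}) and the Cauchy--Schwarz inequality, this yields
$$
\frac1K\int|\theta Z|\,\rho_\sigma\leq\frac CK\sqrt{\frac{kL}a}\sqrt{\frac{KL}W}+\frac{CKL}W\leq\frac{CkL}R.
$$
Hence $|\langle\theta\delta_{g'}\rangle|\leq CkL/R$. Subtracting this from (\ref{eq:low}), we get
\begin{equation}\label{eq:high}
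\langle-\theta\one_{\Omega^c}\delta_{g'}\rangle\geq L\Lambda-CkL/R.
\end{equation}

It remains to discard the values of $|\delta_{g'}|$ that are too small or too large. By (\ref{eq:masses}) and Proposition~\ref{prop:density}(2), each of
$$
\big\langle|\theta\delta_{g'}|\,\one_{|\delta_{g'}|<a/R}\big\rangle,\qquad
\big\langle\one_{\Omega^c}|\delta_{g'}|\,\one_{|\delta_{g'}|<b_j}\big\rangle,\qquad
\big\langle|\delta_{g'}|\,\one_{|\delta_{g'}|>b_{j+1}}\big\rangle
$$
is at most $CkL/R$. On $\Omega$ we have $|\delta_{g'}|\leq\tau\leq b_{j+1}$. Since $|\theta|\leq1$, the inequalities (\ref{eq:low}) and (\ref{eq:high}) imply
\begin{align*}
\big\langle\one_\Omega\,|\delta_{g'}|\,\one_{a/R\leq|\delta_{g'}|\leq b_{j+1}}\big\rangle&\geq L\Lambda-CkL/R,\\
\big\langle\one_{\Omega^c}|\delta_{g'}|\,\one_{b_j\leq|\delta_{g'}|\leq b_{j+1}}\big\rangle&\geq L\Lambda-CkL/R.
\end{align*}
The sum of these gives the first assertion, because $a/R\leq b_j$. The second inequality alone gives the second assertion.
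\end{proof}

\section{Proofs of the main results}

\subsection{Embeddings into Hilbert space}

\begin{proof}[Proof of Theorem~\ref{theo:finite}]
Put $\lambda_j=\Lambda_j(b_{j-1})$. Suppose that $0\leq j\leq J-2$. We apply the first inequality of Proposition~\ref{prop:doubling} at level $j$ with $a=b_{j-1}=R^{-4}b_j$. We then apply the second inequality at level $j+1$ with $a=b_{j-1}/R=R^{-9}b_{j+1}$. This gives
$$
\lambda_{j+2}\geq2\lambda_j-\kappa,\qquad\mbox{where }\kappa=Ck/R.
$$
Therefore $\lambda_J-\kappa\geq2^{J/2}(\lambda_0-\kappa)$.

The interval $[b_{J-1},b_J]$ is the union of $4J$ intervals of the form $[t,2t]$. By Proposition~\ref{prop:density}(1), each of them contributes at most $2t\cdot C/t$ to $\lambda_J$. So $\lambda_J\leq CJ$, and
$$
\lambda_0\leq\kappa+2^{-J/2}\lambda_J\leq CJ2^{-J/2}.
$$

Finally, we compare $\lambda_0$ with $\varepsilon$. For $\delta=\delta_\Gamma$ we have
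$$
|e^{if_0\delta}-1|^2\leq f_0^2\delta^2\,\one_{|\delta|<b_{-1}}+2f_0|\delta|\,\one_{b_{-1}\leq|\delta|\leq b_0}+4\cdot\one_{|\delta|>b_0}.
$$
Recall that $f_0b_{-1}=R^{-2}$ and $f_0b_0=R^2$. By Proposition~\ref{prop:density}(1), the first and third terms each have integral at most $Cf_0L_0/R^2$ against $\rho_\sigma$. Averaging Proposition~\ref{prop:density}(4) over $\sigma$ gives
$$
\varepsilon^2\leq8\lambda_0+C/R^2\leq CJ2^{-J/2}.
$$
By the definition of $\varepsilon$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $J$ be the largest even integer for which Theorem~\ref{theo:finite} applies to $\ell$. Then $J\geq c\sqrt{\log\ell}$. The inclusion $\R^2\subseteq\R^n$ preserves orbit distances. Suppose that $\phi$ has distortion at most $D$, and scale it so that $d(A,B)/D\leq\|\phi(A)-\phi(B)\|\leq d(A,B)$. The pair given by Theorem~\ref{theo:finite} shows that
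$$
D\geq c\,2^{J/4}/\sqrt J.
$$
For large $\ell$ this is at least $2^{c\sqrt{\log\ell}}$.
\end{proof}

\subsection{Embeddings into $L^1$}
We use Kirszbraun's theorem \cite{Kirszbraun}: a $1$-Lipschitz map from a subset of a Hilbert space to a Hilbert space has a $1$-Lipschitz extension to the whole space.

\begin{proof}[Proof of Theorem~\ref{theo:L1}]
Choose $J$ as in the previous proof, and take $\mathcal X$ and $r$ from Theorem~\ref{theo:finite}. Suppose that $\psi:\mathcal X\to L^1$ satisfies $d(A,B)/D\leq\|\psi(A)-\psi(B)\|_1\leq d(A,B)$. Define a map $\Psi$ from $\mathcal X$ to an $L^2$ space by
$$
\Psi(A)(x,t)=\one_{t\leq\psi(A)(x)}-\one_{t\leq0}\qquad(t\in\R).
$$
Then $\|\Psi(A)-\Psi(B)\|^2=\|\psi(A)-\psi(B)\|_1$.

Put $s=r/(25D)$, and let $\mathcal Y$ be a maximal subset of $\mathcal X$ whose orbits have pairwise distances at least $s$. On $\mathcal Y$, the map $\sqrt s\,\Psi$ is $1$-Lipschitz for $d$. Extend it to $S_\ell\cdot\mathcal Y$ by invariance, then to $\R^{2\times\ell}$ by Kirszbraun's theorem, and then average over $S_\ell$. The result is an invariant map $\phi$ that is $1$-Lipschitz for $d$ and equals $\sqrt s\,\Psi$ on $\mathcal Y$.

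Every $A\in\mathcal X$ is within orbit distance $s$ of $\mathcal Y$, so $\|\phi(A)-\sqrt s\,\Psi(A)\|\leq2s$. If $A,B\in\mathcal X$ and $d(A,B)\geq r$, then we get
$$
\|\phi(A)-\phi(B)\|\geq\sqrt{sr/D}-4s=s.
$$
By Theorem~\ref{theo:finite} we have $s\leq C\sqrt J\,2^{-J/4}r$. So $D\geq c\,2^{J/4}/\sqrt J$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Translate all clouds in $\mathcal X$ by one vector of large norm, and extend them by zeros to infinite sequences. If the norm is large enough, then an optimal matching never pairs a nonzero term with a zero term, so the orbit distances do not change. The previous two proofs show that an embedding has distortion at least $c\,2^{J/4}/\sqrt J$ on this set. Here $J$ can be arbitrarily large.
\end{proof}

\section{A single branch}

We end with an example that shows where the factor $2$ in Proposition~\ref{prop:doubling} comes from. It is not used in the proofs.

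Fix a phase difference $s>0$ across a cell, and a small probability $p$. In each branch, independently, distribute $s$ over the $k$ cells as follows. With probability $1-p$, every cell receives $s/k$. With probability $p$, the marked cell receives $-(1-p)s/(pk)$ and the other cells share the remainder equally.

Moving the mark changes this distribution only on a set of probability $p$, so the square root of its density moves by $\sqrt{2p}$. The phase difference across the marked cell has mean $0$. Its average over the $K$ branches has standard deviation at most $s/(k\sqrt{pK})$, which is small compared to $s/k$ when $pK$ is large. So the distribution is both insensitive to the mark and balanced across the marked cells.

The price is that the mean absolute phase difference across the marked cell is $2(1-p)s/k$, about twice its share of $s$. Proposition~\ref{prop:doubling} says that no Lipschitz feature map can avoid this price, and that it has to be paid again on the rare large values at the next level.

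\end{document}
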